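\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\ov}{\overline}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title{Symmetry and uniqueness for the minimization of $\lambda_2(\Omega)$
with a perimeter constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the sets of given perimeter whose second Dirichlet eigenvalue is
smallest. In the plane, the optimal set is unique up to rigid motions and has
two orthogonal axes of symmetry, one of which contains the nodal line. In
dimension $N\ge3$, every optimal set is a body of revolution, has an analytic
boundary without singular points, and is not convex. This settles the questions
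on symmetry and regularity raised by Bucur, Buttazzo and Henrot.
\end{abstract}

\section{Introduction}

Let $\lambda_1(\Om)\le\lambda_2(\Om)\le\dots$ be the Dirichlet eigenvalues of
the Laplacian on $\Om\subset\R^N$, $N\ge2$, and let $P(\Om)$ be the De Giorgi
perimeter. By the Faber--Krahn and isoperimetric inequalities, the ball has the
least $\lambda_1$ for a given volume or a given perimeter. For $\lambda_2$ the
two constraints behave differently. With a given volume the optimum is a pair of
equal balls, whereas no explicit solution is known for
\begin{equation}\label{pb}
\min\{\lambda_2(\Om)\ :\ \Om\subset\R^N,\ |\Om|<\infty,\ P(\Om)\le L\}.
\end{equation}

This problem was introduced by Bucur, Buttazzo and Henrot \cite{BBH}. They proved
existence in every dimension and showed that a planar minimizer is convex and
smooth, with exactly two points of zero curvature. In \cite[Section 4]{BBH} they
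asked whether minimizers are smooth in all dimensions. They also conjectured that
a minimizer has two axes of symmetry when $N=2$, one of them containing the nodal
line, and that it is cylindrically symmetric and not convex when $N\ge3$.
Connectedness was studied in \cite{vdBI}, and numerical results can be found in
\cite{AF,BO}. The strongest theorems known to us are due to De Philippis and
Velichkov \cite{DPV} and to Bogosel \cite{Bog}. They hold for every $\lambda_k$,
and we use them in the following form.

\begin{itemize}
\item Problem \eqref{pb} has solutions among measurable sets, the eigenvalues
being computed with the $H^1$ functions that vanish a.e.\ outside the set. Every
solution is a quasi-minimizer of the perimeter. It is equivalent to a bounded
connected open set, whose eigenfunctions, extended by zero, are continuous. Its
boundary is $C^{1,\alpha}$ outside a closed singular set of dimension at most
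$N-8$ \cite{DPV}.
\item The boundary is analytic outside the singular set, and
$\lambda_2<\lambda_3$ \cite{Bog}.
\end{itemize}
We always take the open representative whose boundary is the support of the
perimeter measure; cracks are thus erased. The results above leave room for
singularities when $N\ge8$ and give no symmetry. We prove the following.
\begin{itemize}
\item For $N=2$, a minimizer has two orthogonal axes of symmetry and its nodal
line lies on one of them (Theorem \ref{thsym}). It is unique up to rigid motions
(Theorem \ref{thuniq}).
\item For every $N$, a minimizer is invariant under $O(N-1)$
(Theorem \ref{thcyl}).
\item For $N\ge3$, its whole boundary is analytic and it is not convex
(Theorem \ref{threg}).
\end{itemize}
We do not prove uniqueness, or flatness of the nodal set, for $N\ge3$.

The symmetries for which the eigenfunction $u$ is even come from cutting and
reflecting, an idea used by Lopes \cite{Lop} and Mari\c s \cite{Mar}, and by
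Hutchings \cite{Hut} for double bubbles. The difficult symmetry is the one for
which $u$ is odd. Averaging a domain with its mirror image does not give it
directly, since $\lambda_2$ satisfies no Brunn--Minkowski inequality \cite{BFL}.
We study instead the nodal domains of $u+u\circ\s$, where $\s$ is a reflection.
Our tools are polarization \cite{BS}, applied to sign-changing functions as in
\cite{BWW}, a rotating version of the moving plane method of Alexandrov and
Serrin \cite{Ser}, nodal counting in the spirit of Lin \cite{Lin}, and one
explicit area estimate.

Section \ref{sec2} treats the plane. It uses Theorem \ref{thcyl}, whose proof in
Section \ref{sec3} relies only on Lemma \ref{test}. Section \ref{sec4} lists what
remains open.

Throughout, $\Om$ is a minimizer, $\lambda=\lambda_2(\Om)$, and $u$ is the second
eigenfunction, extended by zero. The sets $\Om^\pm=\{\pm u>0\}$ are connected by
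Courant's theorem, and $\lambda_1(\Om^\pm)=\lambda$. We put
$Q(v)=\int(|\nabla v|^2-\lambda v^2)$. As $\lambda$ is simple, Hadamard's formula
allows us to normalize $u$ so that, on the regular part of $\p\Om$,
\begin{equation}\label{EL}
|\nabla u|^2=\kappa,
\end{equation}
where $\kappa$ is the sum of the principal curvatures.

\section{The two-dimensional case}\label{sec2}

\subsection{Preliminaries on reflections}

The first lemma holds in any dimension.

\begin{lem}\label{test}
Let $|\Om^*|<\infty$ and $P(\Om^*)\le P(\Om)$. Suppose that $v\in H^1(\R^N)$
vanishes a.e.\ outside $\Om^*$, that $v^\pm\ne0$, and that $Q(v^\pm)=0$. Then
$\Om^*$ is a minimizer, and $\alpha v^+-\beta v^-$ is its second eigenfunction
for some $\alpha,\beta>0$.
\end{lem}

\begin{proof}
The min-max formula gives $\lambda_2(\Om^*)\le\lambda$. So $\Om^*$ is a
minimizer, and in particular is connected. Choose $\alpha,\beta>0$ such that
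$\alpha v^+-\beta v^-$ is orthogonal to its first eigenfunction.
\end{proof}

From now on $N=2$. The set $\Om$ is convex \cite{BBH} with analytic boundary,
hence strictly convex, and $u$ extends analytically across $\p\Om$. By Theorem
\ref{thcyl} we may assume that $u$ is even in $y$ and that
$$\Om=\{x_-<x<x_+,\ |y|<f(x)\}.$$
We call $\{y=0\}$ \emph{the axis} and put $\Pi=\{y>0\}$.

By Melas' theorem \cite{Mel}, the nodal line meets $\p\Om$ at exactly two points.
As there are only two nodal domains, it is a simple analytic arc $\g$ on which
$\nabla u\ne0$, and it meets $\p\Om$ orthogonally. It cannot lie on the axis,
where $u_y=0$. So it has one endpoint $A\in\Pi$, its other endpoint $B$ is the
mirror image of $A$, and it crosses the axis at one point $O=(t,0)$. We take
$\Om^+$ on the right of $\g$, so that $u_x(O)>0$. The points $A,B$ cut $\p\Om$
into two open arcs, the \emph{positive} and the \emph{negative} arc. On them
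$\kappa>0$, while $\kappa(A)=0$. The tangent cones of $\Om^\pm$ at $A$ are two
adjacent quadrants.

Replacing $u(x,y)$ by $-u(-x,y)$ preserves this setting. Thus every statement has
a \emph{dual}, in which signs are exchanged and left and right are exchanged.
Until Theorem \ref{thsym} is proved, we assume for a contradiction that
\begin{equation}\label{H}
\g\mbox{ is not a segment.}
\end{equation}

A \emph{mirror} is a line $\ell$ that meets $\Om$. Let $\s$ be the reflection in
$\ell$, and set
$$W=u+u\circ\s.$$
Then $\Delta W+\lambda W=0$ in the convex set $\Om\cap\s\Om$. Since $W=2u$ on
$\ell$, \eqref{H} shows that $W$ vanishes on no open subset of $\Om\cap\s\Om$.
From now on, a \emph{nodal domain} is a component $K$ of $\{W\ne0\}$. It is
\emph{inner} if $K\subset\Om\cap\s\Om$, and \emph{trapped} if
$K\cup\s K\subset\Pi$.

The mirror is \emph{admissible} if $\s\ov\g\subset\ov\Om$. In that case $W$ has a
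strict sign on each \emph{crescent}, that is, on each component of
$\Om\setminus\s\ov\Om$ or of $\s\Om\setminus\ov\Om$. Hence a nodal domain that is
not inner contains a path ending on the \emph{rim} $\p(\Om\cup\s\Om)$. We fold
paths by the symmetries of $W$ when convenient. All the separation statements
below express the fact that two disjoint paths in a disk cannot have interlaced
endpoints.

\begin{lem}\label{polar}
If $\ell$ is admissible, then $u-u\circ\s$ does not change sign on either side of
$\ell$.
\end{lem}

\begin{proof}
Let $H$ be one side of $\ell$. Put $v=\max(u,u\circ\s)$ on $H$ and
$v=\min(u,u\circ\s)$ elsewhere. Then $Q(v^\pm)=Q(u^\pm)=0$. The function $v$ is
supported in the set $\Om^*$ obtained from $\Om$ by moving to $H$ each component
of $\Om\setminus\s\ov\Om$ on which $u>0$, and to the other side each component on
which $u<0$. Take radial functions about a point of $\ell\cap\Om$. That of
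$\Om^*$ is Lipschitz, and is obtained from that of $\Om$ by exchanging the values
on some pairs of symmetric intervals. Hence $P(\Om^*)=P(\Om)$.

By Lemma \ref{test}, $\alpha v^+-\beta v^-$ is analytic in $\Om\cap\s\Om$. If
$u-u\circ\s$ took both signs in $H\cap\Om\cap\s\Om$, this function would be a
nonzero multiple of $u$ and also of $u\circ\s$. Then $u\circ\s=\pm u$ in
$\Om\cap\s\Om$, and both signs are impossible. The conclusion extends to the
crescents by continuity, since $u-u\circ\s$ keeps a strict sign along each radial
segment that crosses a crescent.
\end{proof}

\begin{lem}\label{two}
If $u\not\equiv u\circ\s$ in $\Om\cap\s\Om$, there is at most one inner nodal
domain.
\end{lem}

\begin{proof}
Suppose that $K_1,K_2$ are two of them. Some nontrivial combination of the
$W1_{K_i}$ is orthogonal to the first eigenfunction of $\Om$ and has $Q=0$, so it
is a multiple of $u$. By analyticity $u$ is a multiple of $W$ in $\Om\cap\s\Om$.
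But $W\circ\s=W$.
\end{proof}

\begin{lem}\label{atA}
Let $\ell$ be the normal to $\p\Om$ at $A$. On either side of $\ell$ there are
curves $\Lambda_0,\dots,\Lambda_k$ issuing from $A$, in this angular order and
with $k\ge2$, on which $W$ has alternating strict signs. The curve $\Lambda_0$
lies in a crescent and $\Lambda_k$ lies on $\ell$.
\end{lem}

\begin{proof}
Use tangential and normal coordinates $(s,\eta)$ at $A$, so that locally
$\Om=\{\eta>g(s)\}$ with $g=O(s^2)$. The analytic extension of $u$ is
$U=bs\eta+\dots$, and we may assume $b>0$. Let
$V(s,\eta)=U(s,\eta)+U(-s,\eta)$, which equals $W$ in $\Om\cap\s\Om$. Its leading
term is a nonzero harmonic polynomial $p$, even in $s$, of degree $m\ge2$.

Put $\delta(s)=g(s)-g(-s)$. We have
$$|\nabla U|^2(s,\eta)-|\nabla U|^2(-s,\eta)
=\nabla V\cdot\nabla\big(U(s,\eta)-U(-s,\eta)\big).$$
Subtracting the equations \eqref{EL} at $s$ and at $-s$ therefore gives
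$$\delta''=2bs\,\p_\eta p(s,0)
+O\big(|s|^{m+1}+|\delta|+|s\delta'|+s^2|\delta''|\big).$$
As $\delta(0)=\delta'(0)=0$, this yields $\delta=O(s^{m+2})$. Then
$V(s,g(s))=U(-s,g(s))=O(\delta)$, so $p(s,0)=0$. Hence
$p=a\,\mathrm{Im}(s+i\eta)^m$ with $a\ne0$ and $m$ odd, and $\delta(s)$ has the
sign of $a$ for small $s>0$.

On the side $s>0$ there is thus a crescent, on which $W$ has the sign of $-a$.
Let $\Lambda_0$ lie in it. For the other curves take short pieces of the rays of
angles $(j-\frac12)\pi/m$, where $1\le j\le k=(m+1)/2$.
\end{proof}

\begin{lem}\label{contact}
Let $p$ and $q=\s p$ belong to $\Pi$, with $q\in\ov{\Om^-}$. If $W(p)=0$ and
$W\ge0$ near $p$, then $q\in\ov\g$, $p\in\p\Om\cap\ov{\Om^+}$ and $p\ne q$.
\end{lem}

\begin{proof}
Near $p$ we have $\s\Om^-\subset\Om^+$ and $\Om^-\subset\s\Om^+$. In particular
$p\in\ov{\Om^+}$. By the strong maximum principle, $p$ and $q$ are not both in
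$\Om$.

Suppose that $q\notin\ov\g$. Then $q$ is on the negative arc, so $u\ge0$ near
$p$, and $p$ is on the positive arc. The inclusion $\s\Om\subset\Om$ near $p$
gives $\kappa(p)\le\kappa(q)$, whereas Hopf's lemma gives
$|\nabla u(p)|>|\nabla u(q)|$. This contradicts \eqref{EL}. So $q\in\ov\g$.

If $p\in\Om$, then $p\in\g$ and $q=A$. The inclusion $\Om^-\subset\s\Om^+$ would
then put a half-plane inside a quadrant. So $p\in\p\Om$. Finally, if $p=q=A$,
then $\s$ exchanges the two quadrants at $A$. Thus $\ell$ is the normal at $A$,
and Lemma \ref{atA} contradicts $W\ge0$.
\end{proof}

\subsection{Rotating the mirror}

Fix a centre $C=(c,0)\in\Om$, with polar coordinates $(r,\theta)$. The subscript
$\psi$ refers to the mirror through $C$ of angle $\psi\in(0,\pi)$.

\begin{lem}\label{sweep}
Let $\s=\s_{\psi_0}$, where $\psi_0=\pi/2$ if $C=O$. Consider the points $p\ne C$
such that $0\le\theta(p)<\psi_0$ and $2\psi_0-\theta(p)\le\pi$. Consider also the
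points $p'$ of the circular arc about $C$ that runs counterclockwise from $p$
(included) to $\s p$ (excluded). Assume that, for all such $p$ and $p'$,
\begin{enumerate}
\item[(i)] if $p'\in\ov{\Om^-}$, then $u(\s p)<u(p')$;
\item[(ii)] if $p\ne p'$ and one of these two points is on $\ov\g$, then the
other is not on $\p\Om\cap\ov{\Om^+}$.
\end{enumerate}
Then $W_{\psi_0}$ has no trapped negative nodal domain.
\end{lem}

\begin{proof}
Let $K$ be one, and put $K_0=(K\cup\s K)\cap\{\theta\le\psi_0\}$. Let $\psi^*$ be
the infimum of the $\psi\le\psi_0$ such that $W_\psi<0$ somewhere in
$K_0\cap\{\theta\le\psi\}$. By continuity $\psi^*<\psi_0$. Choose
$\psi_n\to\psi^*$ and $p_n\in K_0$ with $\theta(p_n)\le\psi_n$,
$W_{\psi_n}(p_n)<0$ and $p_n\to p$.

We first check that $p\ne C$. If $C\ne O$, then $W_{\psi_0}(C)\ne0$ and
$C\notin K$, so $C\notin\ov{K_0}$. If $C=O$, then near $O$
$$W_\psi=2u_x(O)\,r\cos\psi\cos(\psi-\theta)+O(r^2),$$
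which would be positive at $p_n$ for large $n$.

Let $p'=\s_{\psi^*}p$. Then $u(p)+u(p')\le0$, and $p$ or $p'$ belongs to
$\ov{\Om^-}$. Applying (i) to that point gives $W_{\psi_0}(p)<0$. Hence $p$ is an
interior point of $K_0$, and $0<\theta(p)\le\psi^*$. By the definition of
$\psi^*$, we have $W_{\psi^*}\ge0$ near $p$ in $\{\theta<\psi^*\}$. By symmetry
this holds in full neighbourhoods of $p$ and $p'$, and $W_{\psi^*}(p)=0$. Now
Lemma \ref{contact} contradicts (ii).
\end{proof}

Trapped domains do exist when the mirror is tangent to $\g$ at $O$.

\begin{lem}\label{saddle}
Suppose that the mirror $\{x=t\}$ is admissible. Then $W(x,0)$ has a strict sign
for $x>t$ close to $t$. The nodal domain $E$ containing these points is not
inner, and there is a trapped nodal domain of the opposite sign.
\end{lem}

\begin{proof}
Since $W$ is even in $y$, it cannot vanish on an interval of the axis near $O$.
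This gives the first claim. Since $W(O)=0$, the strong maximum principle gives a
nodal domain $K$, of sign opposite to that of $E$, such that
$O\in\ov{K\cap\Pi}$.

Lemma \ref{two} applies, because $u_x(O)>0$. Suppose that $E$ is inner. If $E$
misses the mirror, then $\s E$ is a second inner domain. If $E$ meets the mirror,
then it contains a loop around $O$, and $K$ is a second inner domain. So $E$ is
not inner. It therefore contains a path in the quadrant $\{x\ge t,\,y\ge0\}$ from
a point of the axis near $O$ to the rim. This path and its mirror image cut $K$
off from the axis.
\end{proof}

\subsection{The nodal line in polar coordinates}

We place the origin at the point where the normal at $A$ meets the axis, and
write $A=(r_A,\theta_A)$ in polar coordinates. We set
$$R_c=yu_x-(x-c)u_y=R_0+cu_y.$$
This function equals $-\p_\theta u$ for the centre $(c,0)$. It solves
$\Delta R_c+\lambda R_c=0$ in $\Om$ and vanishes on the axis.

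\begin{prop}\label{mono}
We have $R_0>0$ in $\Om\cap\Pi$. The disk $D=\{r<r_A\}$ satisfies
$\g\subset D\subset\Om$ and $\ov D\cap\p\Om=\{A,B\}$. Moreover $t\ne0$, and no
mirror through the origin has a trapped nodal domain.
\end{prop}

\begin{proof}
Since $\kappa(A)=0$, near $A$ the set $\ov D\setminus\{A\}$ lies in $\Om$, and
$\g$ lies in $D$. The same holds near $B$. So small rotations about the origin
map $\ov\g$ into $\Om$. Lines through the origin of small angle $\psi$ are
therefore admissible mirrors. Divide $u-u\circ\s_\psi$ by $\psi$ and let
$\psi\to0$. Lemma \ref{polar} shows that $R_0$ has a constant sign in
$\Om\cap\Pi$. Along the positive arc near $A$, the radius $r$ increases as one
leaves $A$, so $R_0>0$ there. Thus $R_0>0$ in $\Om\cap\Pi$.

It follows that $r$ increases along both arcs of $\p\Om\cap\Pi$ issuing from $A$,
strictly so by analyticity. This gives $D\subset\Om$ and
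$\ov D\cap\p\Om=\{A,B\}$. On a half-circle of radius $r\ge r_A$, each arc lying
in $\Om$ ends on $\p\Om$, and $u$ is strictly monotone along it. Hence
$\g\subset D$.

Consequently all mirrors through the origin are admissible. They satisfy (i) and
(ii) of Lemma \ref{sweep}, as well as the dual conditions. If $t=0$, Lemmas
\ref{sweep} and \ref{saddle} contradict each other. So $t\ne0$, and Lemma
\ref{sweep} and its dual give the last claim.
\end{proof}

Thus $u$ is nonincreasing in $\theta\in[0,\pi]$, and $u\not\equiv u\circ\s_\psi$
in $\Om\cap\s_\psi\Om$ for $0<\psi<\pi$. The arc $\g\cap\Pi$ is a graph
$\theta=\Theta(r)$, $|t|<r<r_A$, where $\Theta$ is analytic and, by \eqref{H},
not constant.

\begin{lem}\label{enclosed}
Let $\pi/2\le\psi<\pi$. No component $K$ of $\{W_\psi<0\}$ in the closed sector
$S_\psi=\{\psi\le\theta\le\pi\}$ is both disjoint from the mirror and contained
in $\Om\cap\s_\psi\Om$.
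\end{lem}

\begin{proof}
In $S_\psi$ we have $u\le u\circ\s_\psi$, so $K\subset\Om^-$. On the part of $K$
that lies on the axis, $\p_\theta W_\psi=R_0\circ\s_\psi\ge0$. On the rest of
$\p K$, $W_\psi=0$. Green's formula gives
$$\int_K\big(|\nabla W_\psi|^2-\lambda W_\psi^2\big)\le0.$$
Since $\lambda_1(\Om^-)=\lambda$, the even extension in $y$ of $W_\psi1_K$ is a
multiple of $u^-$. By analyticity $u\circ\s_\psi=\pm u$ in $\Om\cap\s_\psi\Om$,
and both signs have been excluded.
\end{proof}

Passing to the dual situation if necessary, we assume $\theta_A\ge\pi/2$.

\begin{prop}\label{theta}
We have $\theta_A>\pi/2$ and $t>0$, and $\Theta$ is increasing.
\end{prop}

\begin{proof}
Let $\psi\ge\pi/2$. As no nodal domain is trapped, each point of $S_\psi$ where
$W_\psi\ne0$ is joined to the axis by a path in $S_\psi\cap\{W_\psi\ne0\}$. We
use this three times.

\emph{Step 1.} Take $\psi=\theta_A$ and prolong the curves $\Lambda_j$ of Lemma
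\ref{atA} to the axis. For $0<j<k$, the component containing $\Lambda_j$ is
separated from the mirror by $\Lambda_{j+1}$ and from the rim by $\Lambda_{j-1}$.
By Lemma \ref{enclosed} it is positive. If $\theta_A=\pi/2$, the dual lemma says
that it is negative too. So $\theta_A>\pi/2$, $k=2$, and $W_\psi<0$ on
$\Lambda_k$. This means that $\Theta(r)<\theta_A$ for $r$ close to $r_A$.

\emph{Step 2.} Suppose that $\Theta$ has a local minimum $\psi\ge\pi/2$,
corresponding to a point $p\in\g$. On the mirror, $W_\psi>0$ just before and just
after $p$. By the strong maximum principle, some negative component has $p$ in
its closure. Join to the axis two points of the mirror close to $p$, one on each
side. These paths separate the negative component from the mirror and from the
rim, contradicting Lemma \ref{enclosed}. Hence all local minima of $\Theta$ are
less than $\pi/2$. Dually, all local maxima are greater than $\pi/2$.

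\emph{Step 3.} Suppose that $t<0$, so that $\Theta$ starts from $\pi$, or that
$t>0$ and $\Theta$ is not increasing. By Steps 1 and 2, $\Theta-\pi/2$ takes
successively the signs $+,-,+$. So does $W_{\pi/2}$ along the vertical mirror.
Join three such points to the axis and reflect the paths in both coordinate axes.
We obtain three nested loops. The nodal domains of the two smaller loops are
distinct and separated from the rim. This contradicts Lemma \ref{two}.
\end{proof}

\subsection{Symmetry}

We now use the vertical mirrors $\{x=c\}$, and write $W^c$ when $c$ varies. Since
$\theta_A>\pi/2$, the point $A$ has negative abscissa, and the mirror $\{x=0\}$
maps $\ov\g$ into $\Om$. Let $c_1>0$ be the first $c\ge0$ for which $\s\ov\g$
meets $\p\Om$, and put
$$c_*=\min(t,c_1).$$
For $0\le c\le c_*$ the mirror is admissible, and its upper endpoint
$T=(c,f(c))$ lies on the positive arc.

\begin{lem}\label{vert}
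Let $0\le c\le c_*$ and take $C=(c,0)$ as centre.
\begin{enumerate}
\item[(a)] $u\ge u\circ\s$ in $\{x>c\}$, with strict inequality in
$\{x>c\}\cap\Om\cap\s\Om$.
\item[(b)] The distance to $C$ increases strictly along $\g$ from $O$ to $A$, and
then along the negative arc from $A$ to the axis. A point of
$\ov{\Om^-}\cap\ov\Pi$ that turns counterclockwise up to $\theta=\pi$ moves in
$\Om^-$, and $u$ decreases strictly.
\item[(c)] A point of $\ov\Om\cap\{x\ge c,\,y\ge0\}$ that turns clockwise down to
$\theta=0$ moves in $\Om$, and $u$ increases strictly.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $c<t$, then $u(O)=0>u(\s O)$. If $c=t$, then $u_x(O)>0$. Apply Lemma
\ref{polar} and the strong maximum principle.

(b) Use polar coordinates about the origin. On $\g\cap\Pi$ we have $u_r\ge0$,
because $\Theta'\ge0$. Therefore
$$R_c=R_0\Big(1-\frac cr\cos\theta\Big)+c\,u_r\sin\theta>0
\quad\mbox{on }\g\cap\Pi,$$
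since $r>t\ge c$. On the upper half of the negative arc, $R_0\ge0$ and $u_y>0$,
so $R_c\ge0$. As $\lambda_1(\Om^-\cap\Pi)>\lambda$, the maximum principle gives
$R_c>0$ in $\Om^-\cap\Pi$. These signs imply (b), since $\p\Om$ contains no
circular arc.

(c) It is enough to prove that $R_c\ge0$ in $Z=\Om\cap\{x>c,\,y>0\}$. Let
$X_c=(y,c-x)$, let $n$ and $\tau$ be the outer normal and the tangent of $\p\Om$,
and put $\varphi_c=X_c\cdot n$. On $\p\Om$ we have $R_c=u_n\varphi_c$ and
$u_{nn}=-\kappa u_n$. Denoting derivatives in arclength by primes, we get from
\eqref{EL}
$$2u_n\p_nR_c=-2\kappa^2\varphi_c+\kappa'\,X_c\cdot\tau
=\varphi_c''-\kappa^2\varphi_c .$$
Hence
\begin{equation}\label{wronski}
R_0\,\p_nR_c-R_c\,\p_nR_0=\tfrac12(\varphi_0\varphi_c'-\varphi_c\varphi_0')'
\quad\mbox{on }\p\Om.
\end{equation}
By (a), $R_c=yu_x\ge0$ on the vertical side of $Z$.

Suppose that $K$ is a component of $Z\cap\{R_c<0\}$. Its boundary is piecewise
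analytic, and $\int_{\p K}(R_0\p_nR_c-R_c\p_nR_0)=0$ by Green's formula. The axis
contributes nothing. The part of $\p K$ in $\Om\cap\Pi$ is not empty, and its
contribution is strictly positive by Hopf's lemma. On an arc of $\p K\cap\p\Om$
we have $u_n<0$, hence $\varphi_0\le0\le\varphi_c$, and $\varphi_c=0$ at the
endpoints. By \eqref{wronski} such an arc contributes
$\frac12[\varphi_0\varphi_c']\ge0$. This is a contradiction.
\end{proof}

\begin{lem}\label{notrap}
The function $W^c$ has no trapped negative nodal domain if $0\le c\le c_*$, and
no trapped positive one if $0\le c<c_*$.
\end{lem}

\begin{proof}
We apply Lemma \ref{sweep} with $\psi_0=\pi/2$. For a point $p'$, let $p''$ be
whichever of $p'$ and $\s p'$ lies in $\{x\ge c\}$.

\emph{Negative domains.} Condition (i) is Lemma \ref{vert}(b). To check (ii), let
$p\ne p'$. If $p\in\ov\g$, then $p'\in\Om^-$ by (b). If $p'\in\ov\g$, then
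$p''\in\ov\Om$ and $\theta(p'')>\theta(p)$, so $p\in\Om$ by (c).

\emph{Positive domains.} We check the dual conditions. Now $p$ is on the left of
the mirror, and $p'$ runs clockwise from $p$ to $\s p$. By (b), no two distinct
points of $\ov\Pi$, one on $\ov\g$ and one on $\p\Om\cap\ov{\Om^-}$, are
equidistant from $C$. This is the dual of (ii).

It remains to show that $u(\s p)>u(p')$ when $p'\in\ov{\Om^+}$. If $p'\ne p$,
then (a) gives $p''\in\ov{\Om^+}$ and $u(p'')\ge u(p')$. Since
$\theta(p'')>\theta(\s p)$, (c) gives $u(\s p)>u(p'')$.

Now let $p'=p$. By (a), applied to a mirror $\{x=c'\}$ with $c<c'<c_*$, the
reflection of $p$ in that mirror belongs to $\ov\Om$. Strict convexity gives
$\s p\in\Om$. If $p\in\Om$, we conclude by (a). If $p\in\p\Om$, then
$u(\s p)\ge0$ and we must exclude $\s p\in\g$. But by (a),
$\Om^-\subset\s\Om^-$ near $\s p$. At that point the first set would be tangent
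to a half-plane, while the second is locally empty or tangent to a quadrant.
\end{proof}

The last ingredient is quantitative. Let $j_0>2.4048$ and $j_1<3.8318$ be the
first positive zeros of the Bessel functions $J_0$ and $J_1$.

\begin{lem}\label{area}
Let $x_-<c<x_+$ and $a=\min(c-x_-,x_+-c)$. The set
$$F=\{|x-c|\le a,\ |y|\le f(c+|x-c|)\}$$
satisfies $\lambda|F|<3\pi j_0^2$.
\end{lem}

\begin{proof}
Consider the ellipse with semi-axes $\alpha=3^{1/4}$ and $\beta=1$. Its squared
perimeter is at most $2\pi^2(\alpha^2+\beta^2)$. Transplanting the odd function
$J_1(j_1r)\cos\theta$ from the unit disk shows that its second eigenvalue is at
most $j_1^2(\frac3{4\alpha^2}+\frac1{4\beta^2})$. By minimality,
\begin{equation}\label{ellipse}
\lambda P(\Om)^2\le(2+\sqrt3)\pi^2j_1^2<541 .
\end{equation}

Put $h(s)=f(c+s)$, $\rho=a/(1+1/\sqrt2)$ and $s_0=\rho/\sqrt2$, so that
$a-s_0=\rho$. Let $l_+$ and $l_-$ be the lengths of the parts of $\p\Om\cap\Pi$
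on the right and on the left of $\{x=c\}$. On $(0,a)$ we have
$$\rho\sqrt{1+h'^2}\ge\sqrt{\rho^2-(s-s_0)^2}-(s-s_0)h'.$$
Integrating by parts, we find
$$\rho l_+\ge\rho\int_0^a\sqrt{1+h'^2}\,ds+\rho h(a)
\ge\Big(\frac{3\pi}8+\frac14\Big)\rho^2+\frac{|F|}4-s_0h(0).$$
On the other hand,
$$\rho l_-\ge\rho\,\frac{a+h(0)}{\sqrt2}
=\Big(\frac1{\sqrt2}+\frac12\Big)\rho^2+s_0h(0).$$
Adding gives $|F|/4\le\rho P(\Om)/2-\mu\rho^2$, where
$\mu=\frac{3\pi}8+\frac34+\frac1{\sqrt2}>2.635$. Hence $|F|\le P(\Om)^2/(4\mu)$.
By \eqref{ellipse}, $\lambda|F|<51.4$, whereas $3\pi j_0^2>54.5$.
\end{proof}

We can now reach a contradiction with \eqref{H}.

\begin{theo}\label{thsym}
For $N=2$, every minimizer of \eqref{pb} has two orthogonal axes of symmetry. The
second eigenfunction is even with respect to one of them and odd with respect to
the other, and its nodal line is the chord that $\Om$ cuts on the latter.
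\end{theo}

\begin{proof}
Assume \eqref{H}. For $0\le c<t$, let $G_c$ be the negative nodal domain of $W^c$
that contains $(c,0)$, and let $N_c$ be the positive one that contains the points
of the mirror just below $T$.

\emph{Step 1: $G_c$ is inner for $0\le c<c_*$.} Otherwise $G_c$ contains a path
in the quadrant $\{x\ge c,\,y\ge0\}$ from $(c,0)$ to the rim. This path and its
mirror image cut $N_c$ off from the axis, contradicting Lemma \ref{notrap}.

\emph{Step 2: the case $t\le c_1$.} Apply Lemma \ref{saddle}. By Lemma
\ref{notrap} the trapped domain is positive, so $E$ is negative. Thus $W^t<0$ on
a path that starts with a short interval $(t,t+\varepsilon]$ of the axis and ends
in a crescent. Let $c<t$ be close to $t$. Since $u_x>0$ near $O$, we have $W^c<0$
on $[c,t+\varepsilon]$. By continuity $W^c<0$ on the rest of the path, and the
path still ends in a crescent. So $G_c$ is not inner, contradicting Step 1.

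In the remaining steps $c=c_1<t$. The property of not being inner is open in $c$,
so $G=G_c$ is inner. By the Faber--Krahn inequality,
\begin{equation}\label{G}
\lambda|G|\ge\pi j_0^2 .
\end{equation}

\emph{Step 3: $\s A\in\p\Om$.} Some $q\in\ov\g\cap\ov\Pi$ has $\s q\in\p\Om$. The
point $\s q$ moves to the right as $c$ grows, so $q$ is on the left of the
mirror. In particular $q\ne O$. Suppose that $q\ne A$, and turn $q$ slightly
clockwise about $(c,0)$. It enters $\Om^+$, because $R_c(q)>0$. Its mirror image
leaves $\ov\Om$, by Lemma \ref{vert}(c). This contradicts Lemma \ref{vert}(a).

\emph{Step 4: $N_c$ carries a subsolution.} By Lemma \ref{vert}(a), the
reflection of the boundary arc from $A$ to $T$ lies in $\ov\Om$. At $\s A$, the
curve $\s\p\Om$ has zero curvature and $\p\Om$ has positive curvature. If they
were tangent there, $\s\p\Om$ would lie outside $\ov\Om$ on both sides of $\s A$.
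So they cross transversally, and a negative crescent begins at $\s A$.

By Lemma \ref{notrap}, the nodal domain containing this crescent is not trapped.
It contains a path in the quadrant $\{x\ge c,\,y\ge0\}$ from a point of the rim
just beyond $\s A$ to the axis. This path separates $N_c$ from all the crescents
further along the rim.

Let $\widehat N$ be the union of $N_c$ and its reflection in the axis. We have
shown that, in this quadrant, $\widehat N$ lies in the union of $\Om\cap\s\Om$
and the part of $\Om\setminus\s\Om$ situated between $T$ and $\s A$. By symmetry,
$\widehat N$ is contained in the set $F$ of Lemma \ref{area}, and so is $G$.
Moreover $\widehat N$ meets $\p\Om$ only on the positive arc, and $\s\p\Om$ only
on the reflection of that arc. Near the positive arc $u=u^+$, which is a
subsolution. Hence $-\Delta W\le\lambda W$ in $\widehat N$. As $W=0$ on
$\p\widehat N$,
\begin{equation}\label{sub}
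\int_{\widehat N}|\nabla W|^2\le\lambda\int_{\widehat N}W^2 .
\end{equation}

\emph{Step 5: counting areas.} The sets $\{W>\tau\}\cap\widehat N$, $\tau>0$, are
symmetric about the point $(c,0)$ and disjoint from $G$. We claim that, for
almost every $\tau$, they satisfy
\begin{equation}\label{iso}
(\mbox{perimeter})^2\ge8\pi\,(\mbox{area}).
\end{equation}
For a pair of components exchanged by the symmetry, this is the isoperimetric
inequality. A symmetric component, of area $m$, contains a loop around $(c,0)$,
so $G$ lies in one of its holes. Its squared perimeter is then at least
$$4\pi\big(\sqrt{m+|G|}+\sqrt{|G|}\big)^2\ge4\pi(m+4|G|)\ge8\pi m,$$
because $m\le|F|<4|G|$ by \eqref{G} and Lemma \ref{area}. Summing the perimeters
gives \eqref{iso}.

By \eqref{iso} and the coarea formula, rearranging $W1_{\widehat N}$ as the same
radial decreasing function on two equal disks does not increase its Dirichlet
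integral. So \eqref{sub} yields $\lambda|\widehat N|\ge2\pi j_0^2$. Together with
\eqref{G} this gives $\lambda|F|\ge3\pi j_0^2$, contradicting Lemma \ref{area}.

\emph{Conclusion.} Assumption \eqref{H} is false, so $\g$ is the vertical segment
$AB$. Let $\s$ be the reflection in this line. By Schwarz reflection,
$u\circ\s=-u$ in $\Om\cap\s\Om$. Then $u$ vanishes on $\p(\Om\cap\s\Om)$. Its
only zeros in $\Om$ are on $\g$, so $\Om=\s\Om$.
\end{proof}

\subsection{Uniqueness}

Once the nodal line is straight, the Brunn--Minkowski inequality for $\lambda_1$
\cite{BL} can be applied to the half-domains. These have corners, so we include
the discussion of equality, which follows Colesanti \cite{Col}.

\begin{theo}\label{thuniq}
For $N=2$, the minimizer of \eqref{pb} is unique up to rigid motions.
\end{theo}

\begin{proof}
Let $\Om_0,\Om_1$ be two minimizers, centred at the origin, with nodal lines on
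$\{x=0\}$. Put $D_i=\Om_i\cap\{x>0\}$ and $D=(D_0+D_1)/2$. Then $D$ is the right
half of $(\Om_0+\Om_1)/2$, whose perimeter is $L$. Odd extension and minimality
give $\lambda_1(D)\ge\lambda$.

Let $u_i>0$ be the first eigenfunction of $D_i$. By \cite{BL}, $v_i=-\log u_i$ is
convex. It is strictly convex, being analytic and infinite on the boundary, and
$\Delta v_i=\lambda+|\nabla v_i|^2$. For $z\in D$ define
$$v(z)=\min\Big\{\frac{v_0(z_0)+v_1(z_1)}2\ :\ z_0+z_1=2z\Big\}.$$
This function is convex and locally semiconcave, hence locally $C^{1,1}$. The
minimizing pair is unique and depends continuously on $z$, and
$\nabla v(z)=\nabla v_0(z_0)=\nabla v_1(z_1)$.

Let $M=D^2v_0(z_0)-D^2v_1(z_1)$. Testing $v(z+h)$ with the points
$z_0+(I-\varepsilon M)h$ and $z_1+(I+\varepsilon M)h$ gives, for a.e.\ $z$,
$$\Delta v\le\lambda+|\nabla v|^2-\varepsilon|M|^2+O(\varepsilon^2|M|^2).$$
So $w=e^{-v}$ satisfies $-\Delta w\le\lambda w$, strictly where $M\ne0$, and $w$
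tends to $0$ at $\p D$. Multiply by $(w-\delta)^+$ and let $\delta\to0$. We find
$\lambda_1(D)<\lambda$ unless $M\equiv0$. Hence $M\equiv0$.

Near a regular value of $\nabla v_0$, the inverses of $\nabla v_0$ and
$\nabla v_1$ then have the same differential, so $z_1-z_0$ is constant there.
Thus $u_1$ is a multiple of a translate of $u_0$ on an open set. By analyticity
this holds on the intersection of their convex domains. Both functions are
positive inside their domains and vanish on the boundaries, so $D_1$ is a
translate of $D_0$. Therefore $\Om_1=\Om_0$.
\end{proof}

\section{The $N$-dimensional case}\label{sec3}

\subsection{Cylindrical symmetry}

\begin{lem}\label{plane}
For every two-dimensional subspace $E\subset\R^N$, the function $u$ is even with
respect to some hyperplane whose normal lies in $E$.
\end{lem}

\begin{proof}
For a half-space $H$, put
$$q^\pm(H)=\int_H\big(|\nabla u^\pm|^2-\lambda(u^\pm)^2\big),\qquad
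a^\pm(H)=\frac{|\Om^\pm\cap H|}{|\Om^\pm|}.$$
Apply the Faber--Krahn inequality to the even extension of $u^\pm|_H$. It gives
$\delta\in(0,1/2)$ such that $q^\pm(H)\ge0$ whenever $a^\pm(H)<\delta$. Set
$$\Phi^\pm=q^\pm+(\delta-a^\pm)^+-(a^\pm-1+\delta)^+.$$
Since $Q(u^\pm)=0$, these functions change sign when $H$ is replaced by the
opposite half-space. They can vanish only if $\delta\le a^\pm\le1-\delta$ and
$q^\pm=0$.

Let $\Om\subset B_R$, and consider $H=\{z\cdot e>s\}$ with $e\in E$, $|e|=1$ and
$|s|\le R$. The map $(\Phi^+,\Phi^-)$ is constant for $s=R$ and for $s=-R$. So it
defines a continuous odd map from $S^2$ to $\R^2$. By the Borsuk--Ulam theorem it
vanishes at some $H$. Exchanging the two sides if necessary, we may assume that
the perimeter of $\Om$ in the open half-space $H$ is at most $P(\Om)/2$.

Let $\Om^*$ be the union of $\Om\cap H$ and its mirror image, and let $v$ be the
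even extension of $u|_H$. By Lemma \ref{test}, $\Om^*$ is a minimizer with second
eigenfunction $V=\alpha v^+-\beta v^-$. Let $K$ be a component of
$\{u>0\}\cap\{V>0\}$ that meets $H$. By analyticity $V=\alpha u$ in $K$, so both
functions vanish on $\p K$. The sets $\{u>0\}$ and $\{V>0\}$ are connected, hence
both equal $K$. Thus $u^+=v^+$. In the same way $u^-=v^-$, so $u=v$.
\end{proof}

\begin{theo}\label{thcyl}
Let $N\ge2$. In suitable orthonormal coordinates $(x,y)\in\R\times\R^{N-1}$, the
minimizer $\Om$ and its second eigenfunction are invariant under the action of
$O(N-1)$ on $y$.
\end{theo}

\begin{proof}
Place the origin at the barycentre of $u^2$, which lies on every hyperplane of
symmetry of $u$. Let $\mathcal N$ be the compact set of unit normals to these
hyperplanes. For $e\in\mathcal N$, let $E_e$ be spanned by $e$ and by the vectors
$e'\perp e$ such that $u$ is invariant under the rotations of the plane $(e,e')$.
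These rotations and the reflection in $e^\perp$ generate $O(E_e)$, which
therefore preserves $u$.

We claim that the elements of $\mathcal N$ close to $e$ lie in $E_e$. Otherwise
there are $e_n\in\mathcal N\setminus E_e$ with $e_n\to e$. Acting by $O(E_e)$, we
may assume that $e_n=a_ne+b_ne_n'$, where $e_n'\perp E_e$ is a unit vector and
$0\ne b_n\to0$. We may also assume that $e_n'\to e'$. The product of the
reflections in $e^\perp$ and $e_n^\perp$ is a rotation of the plane $(e,e_n')$,
whose angle is nonzero and tends to $0$. Suitable powers of it converge to any
given rotation of the plane $(e,e')$. So $e'\in E_e$, which is absurd.

Thus finitely many of the subspaces $E_e$ cover $\mathcal N$. If all of them had
dimension at most $N-2$, some two-dimensional subspace would meet each of them
only at $0$, contradicting Lemma \ref{plane}. So some $E_e$ has dimension at
least $N-1$. Finally, $\Om$ inherits the symmetries of $u$, since it coincides
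a.e.\ with $\{u\ne0\}$.
\end{proof}

\subsection{Regularity and failure of convexity}

\begin{theo}\label{threg}
For $N\ge3$, every minimizer of \eqref{pb} has an analytic boundary, with no
singular point, and is not convex.
\end{theo}

\begin{proof}
The singular set is invariant under $O(N-1)$ and has dimension at most $N-8$.
Orbits off the axis of revolution have dimension $N-2$, so the singular set lies
on that axis. At a point of $\p\Om$ on the axis, any blow-up of $\Om$ is a
nontrivial perimeter minimizing cone, again invariant under $O(N-1)$. For the
same reason this cone is smooth off the axis. Its boundary thus consists of
circular cones $\{x=m|y|\}$, and such a cone has zero mean curvature only for
$m=0$. So the blow-up is a half-space, and the point is regular by the regularity
theorem for quasi-minimizers (see \cite[Part III]{Mag}). Analyticity follows from
\cite{Bog}.

For the second claim we adapt an argument of Lin \cite{Lin}. Suppose that $\Om$
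is convex. Its boundary is analytic, so it contains no flat disk. Hence
$n\cdot y>0$ at every boundary point off the axis. There the principal curvatures
in the directions of rotation equal $n\cdot y/|y|^2$, so $\kappa>0$. By
\eqref{EL}, $u_n$ does not vanish off the axis, and we may assume that $u_n\le0$
on $\p\Om$.

Let $\Om'=\Om\cap\{y_1>0\}$. Then $\p u/\p y_1\le0$ on $\p\Om'$. The number
$\lambda_1(\Om')$ is an eigenvalue of $\Om$ with an eigenfunction odd in $y_1$.
The first two eigenvalues of $\Om$ are simple, with eigenfunctions even in $y_1$,
so $\lambda_1(\Om')>\lambda$. The maximum principle gives $\p u/\p y_1\le0$ in
$\Om'$. Since $u=0$ on $\p\Om$, it follows that $u\ge0$, a contradiction.
\end{proof}

\section{Further remarks and open questions}\label{sec4}

\subsection{The nodal set for $N\ge3$}
We expect that in every dimension the eigenfunction is odd with respect to a
hyperplane orthogonal to the axis of revolution. Our proof does not give this. In
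the plane, a trapped domain lies on one side of the axis, where a rotation of $u$
is monotone. For $N\ge3$ the corresponding domain is a ring around the axis, and
no rotation is monotone on it.

\subsection{Uniqueness for $N\ge3$}
The proof of Theorem \ref{thuniq} uses the convexity of minimizers and the
linearity of the perimeter under Minkowski addition. Both fail for $N\ge3$, the
first by Theorem \ref{threg}. Uniqueness would therefore need a new argument,
even if the nodal set were known to be flat.

\subsection{Higher eigenvalues}
Lemma \ref{plane} balances two nodal domains at once, and Lemma \ref{test} rests
on the fact that the second eigenfunction has exactly two of them. We do not know
whether minimizers of $\lambda_k$, $k\ge3$, must have any symmetry.

\end{document}
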